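# Conforming finite element BGG complexes on simplicial meshes in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every homogeneous constant-coefficient resolution of a finite-dimensional space has a conforming finite element discretization. The result holds in every dimension, on every simplicial mesh, and with any prescribed Sobolev regularity. The spaces have local degrees of freedom, the correct cohomology, and local $L^p$-bounded commuting projections. This covers the Hessian, elasticity, divdiv, conformal and Stokes complexes. For affine-invariant complexes we give a second family, which contains both the Whitney forms and the Argyris element. Conversely, an elliptic operator with infinite-dimensional kernel admits no such discretization.

## 1. Introduction

### 1.1 Previous results

For the de Rham complex, finite element exterior calculus provides conforming spaces, the correct cohomology and local bounded commuting projections in every dimension [1, 3, 14]. Bonizzoni, Hu, Kanschat and Sap [7] ask for a similarly systematic discretization of the Bernstein–Gelfand–Gelfand (BGG) complexes [4, 9]. To my knowledge, the best results are the following.

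- **Cubical meshes.** Complexes of form-valued forms are discretized in any dimension in [7], with extensions to hierarchical splines [8] and sparse grids [21]. The conformal complexes are left open in [7].
- **Simplicial meshes, $n\le3$.** Conforming complexes have been built for particular operators. See [5, 10, 23] for elasticity, Hessian, divdiv and Stokes, and [15, 20, 22] for the conformal complexes.
- **Simplicial meshes, any $n$.** Hu, Lin and Wu [17] construct scalar $C^r$ elements. Hu and Lin [19] construct form-valued forms with relaxed conformity, leaving the complex property and the cohomology open. They note that existing conforming constructions are either dimension-specific or restricted to the last slots of a complex.
- **Abstract frameworks.** Finite element systems [11, 12] and trace structures [16] yield the cohomology, and in [16] bounded projections, provided that locally exact elements are given.

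We construct conforming complexes for all dimensions and all slots.

### 1.2 Setting

Let $n\ge2$. Let $E^i=\bigoplus_{w\ge0}E^i_w$, $0\le i\le L$, be nonzero finite-dimensional real vector spaces, graded by an integer *weight* $w$. A constant-coefficient operator is *homogeneous* if its block from weight $w$ to weight $w'$ is homogeneous of order $w'-w$, and is zero when $w'<w$.

A complex of homogeneous operators $D=D^i$, from $E^i$-valued to $E^{i+1}$-valued fields on $\mathbb R^n$, is of **finite type** if

$$0\to K\to \mathcal P\otimes E^0\xrightarrow{D}\cdots\xrightarrow{D}\mathcal P\otimes E^L\to0$$

is exact with $0<\dim K<\infty$. Here $\mathcal P$ denotes the polynomials. Give $x^\alpha e$, with $e\in E_w^i$, the weight $|\alpha|+w$. Then $K=K_0\oplus\dots\oplus K_J$ is graded.

The Hessian, elasticity, divdiv, conformal Hessian and conformal deformation complexes are of finite type in every dimension in which they are defined. Their local exactness [4, 9] gives polynomial exactness by Taylor expansion.

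Let $\Omega$ be a bounded Lipschitz polyhedral domain with a triangulation $\mathcal T$. Write $\partial\Omega=\Gamma\cup\Gamma'$, where $\Gamma,\Gamma'$ are subcomplexes and are $(n-1)$-manifolds, possibly empty, with common boundary $\Gamma\cap\Gamma'$. We extend fields on $\Omega$ by zero and regard them as distributions on $O=\mathbb R^n\setminus\Gamma'$. This encodes homogeneous boundary conditions on $\Gamma$.

Let $\mathbb H^a(E)$ consist of such fields with $u_w\in H^{a-w}(O)\otimes E_w$ for every $w$. Fix integers $a_0\le\dots\le a_L=a_{L+1}$, with $a_i$ at least every weight of $E^i$, and set

$$\mathcal H^i=\{u\in\mathbb H^{a_i}(E^i): Du\in\mathbb H^{a_{i+1}}(E^{i+1})\}.$$

If each $E^i$ has a single weight and $a_i$ equals that weight, this is the usual space $H(D)=\{u\in L^2:Du\in L^2\}$.

**Definition.** A *stable finite element discretization* assigns to every $(\Omega,\Gamma,\mathcal T)$ spaces $V^i$ with the following properties.

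- **(P1)** There are a fixed polynomial space $S^i$ and degrees of freedom attached to simplices, unisolvent for $S^i$ on each cell. The space $V^i$ consists of the piecewise-$S^i$ fields whose degrees of freedom are single-valued and vanish on $\Gamma$.
- **(P2)** $V^i\subset\mathcal H^i$ and $DV^i\subset V^{i+1}$.
- **(P3)** $H^i(V^\bullet)\cong H^i(\bar\Omega,\Gamma;\mathbb R)\otimes K$. For $\Gamma=\emptyset$ or $\Gamma=\partial\Omega$, the inclusion into $\mathcal H^\bullet$ induces an isomorphism in cohomology.
- **(P4)** There are projections $\Pi:L^1(\Omega)\otimes E^i\to V^i$ with $\Pi D=D\Pi$ on $\mathcal H^i$. For every cell $T$ and $1\le p\le\infty$,
$$\sum_w h_T^w\|(\Pi u)_w\|_{L^p(T)}\le C\sum_w h_T^w\|u_w\|_{L^p(\omega_T)}.$$

Here $h_T=\operatorname{diam}T$, and $\omega_T$ consists of $T$ and two layers of cells around it. The constant depends on the mesh only through its shape regularity.

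### 1.3 New results

**Theorem A (all complexes of finite type).** Choose integers $r_2,\dots,r_n,k$ with

$$r_2\ge J+n-2,\qquad r_2\ge 2a_{i+1}-w-2\ \text{ whenever }E^i_w\ne0,\qquad r_{c+1}\ge2r_c,\qquad k\ge2r_n+1.\tag{1}$$

Let $V^i$ consist of the $u\in\mathcal H^i$ such that, for every $w$:

- $u_w$ is piecewise polynomial of degree at most $k-w$;
- on each simplex of codimension $c\ge2$, its derivatives of order at most $r_c-w$ are single-valued, and vanish if the simplex lies in $\Gamma$.

Then $V^\bullet$ is a stable finite element discretization.

Across facets, these spaces have only the continuity that $\mathcal H^i$ requires. The following values of $r_2$ are admissible, with $k\ge2^{n-1}r_2+1$.

| Complex | Spaces | $r_2$ |
|---|---|---|
| Hessian | $H(D)$ | $n$ |
| Elasticity (Calabi) | $H(D)$ | $\max(3,n)$ |
| Conformal deformation, $n\ge3$ | $H(D)$ | $\max(5,n+1)$ |
| Stokes | de Rham, with $a_i=i$ except $a_{n-1}=n$ | $n$ |

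For the second family, call a finite-type complex *affine* if each $E^i$ is a $GL_n$-invariant space of covariant tensors of rank $m_i$, placed in weight $m_i$, and $D$ commutes with affine changes of coordinates. Let $\ell$ be the largest number of times that one index occurs in a nonzero component of these tensors. The de Rham complex has $\ell=1$. The BGG complexes of form-valued forms in [4, 7] have $\ell=2$.

In affine coordinates, give $x^\alpha\,dx_{j_1}\otimes\dots\otimes dx_{j_m}$ the *multidegree* $\alpha+e_{j_1}+\dots+e_{j_m}$. Let $\mathcal P_k^-(E)$ consist of the polynomial fields whose multidegrees have all entries at most $k$ in **every** affine coordinate system. Imposing this in just one system gives the tensor-product shape functions of [7].

**Theorem B (affine-invariant family).** For an affine complex, choose integers with

$$r_1\ge\ell-1+\max_i(a_i-m_i),\qquad r_{c+1}\ge2r_c,\qquad k\ge2r_n+1.$$

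Let $V^i$ consist of the piecewise-$\mathcal P_k^-(E^i)$ fields with the following continuity. For each simplex $F$ of codimension $c\ge1$, take affine coordinates $(t,y)$, $y\in\mathbb R^c$, with $F\subset\{y=0\}$. The terms of degree at most $r_c$ in $(y,dy)$ agree on all cells containing $F$, and vanish if $F\subset\Gamma$.

Then $V^\bullet$ is a stable finite element discretization.

For the de Rham complex with $r=0$, these are the spaces $\mathcal P_k^-\Lambda^i$ of [1]. The single choice $r_c=2^{c-1}$, $k=2^n+1$ works for all $H(D)$ complexes of form-valued forms. The Hessian complex then starts with the $C^1$ element of [17], which is the Argyris element when $n=2$. For that space the conditions on $r$ and $k$ are necessary [18].

**Theorem C (converse).** Let $D^0$ be a constant-coefficient operator, homogeneous of positive order, whose symbol is injective on $\mathbb R^n\setminus0$.

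1. If its polynomial kernel is finite-dimensional, then $D^0$ begins a finite-type complex, to which Theorem A applies.
2. Otherwise, on every sufficiently fine mesh, there is no linear map $\Pi$ from smooth fields to piecewise polynomials of bounded degree that fixes constants, preserves the equation $D^0u=0$ in $\Omega$, and satisfies $\|\Pi u\|_{L^2(T)}\le C\|u\|_{H^s(\omega_T)}$ on all cells. Here $C$ and $s$ may even depend on the mesh.

For $H(D)$ complexes with $\Gamma=\emptyset$ or $\partial\Omega$, (P2)–(P4) and [2, §3] give uniform discrete Poincaré inequalities and stable, quasi-optimal mixed methods for every Hodge Laplacian. For $\Gamma=\emptyset$, the Bramble–Hilbert lemma gives optimal approximation order for $\Pi$.

There are two limitations. The degrees grow exponentially with $n$, and for $n=3$ they often exceed those of specially designed elements. Also, the extra smoothness data vanish on $\Gamma$, so optimal approximation order near $\Gamma$ is not claimed.

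## 2. Comparison with the de Rham complex

The following lemma extends the twisted-complex description of BGG complexes [4, 9] to all complexes of finite type.

**Lemma 1.**

(a) There is a differential operator $\Psi$, from $E^i$-valued fields to $K$-valued $i$-forms, with $d\Psi=\Psi D$. It sends $p\in K$ to the constant function with value $p$.

(b) Let $X_w$ be spaces of scalar distributions with $\partial_bX_w\subset X_{w+1}$ for $b=1,\dots,n$. Then
$$\dim H^i\Big(\bigoplus_wX_w\otimes E^\bullet_w,\ D\Big)\le\sum_{j=0}^J\dim K_j\cdot\dim H^i(X_{j+\bullet}\otimes\Lambda^\bullet,\ d).$$

(c) The symbol sequence $(E^\bullet,\sigma(\xi))$ is exact for $\xi\in\mathbb R^n\setminus 0$. Every distributional solution of $D^0u=0$ on $\mathbb R^n$ is a polynomial.

*Proof.* Let $\partial_b^K$ denote differentiation acting on $K$. Put $\tilde E^i=\Lambda^i\otimes K$, give $\Lambda^i\otimes K_j$ the weight $i+j$, and set
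$$\nabla=e^{x\cdot\partial^K}\,d\,e^{-x\cdot\partial^K}=d-\sum_b dx_b\wedge\partial_b^K .$$
This operator is homogeneous. On polynomials it resolves $K$, embedded by $p\mapsto e^{x\cdot\partial^K}p$. The embedding preserves weights and commutes with differentiation.

The graded duals of $\mathcal P\otimes E^\bullet$ and $\mathcal P\otimes\tilde E^\bullet$ are therefore graded free resolutions of the same $\mathbb R[\partial]$-module $K^*$. By the comparison theorem for free resolutions, they are homotopy equivalent over the identity of $K^*$. Transposing gives homogeneous operators with
$$\nabla\Phi=\Phi D,\qquad D\Phi'=\Phi'\nabla,\qquad 1-\Phi'\Phi=D\Theta+\Theta D,\qquad \Phi p=e^{x\cdot\partial^K}p\quad(p\in K).$$
Then $\Psi=e^{-x\cdot\partial^K}\Phi$ proves (a).

Homogeneous operators preserve the spaces in (b). Hence $\Phi$ embeds the cohomology for $D$ into that for $\nabla$. The latter complex is filtered by $j$, with the stated de Rham complexes, tensored with $K_j$, as quotients. This proves (b).

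Taking $X_w=\mathbb Re^{\xi\cdot x}$ gives exactness of the symbol. Finally, if $D^0u=0$, then $\Psi u$ is a constant $p$, and $u=\Phi'e^{x\cdot\partial^K}p$. ∎

## 3. Trace systems

We use a version of finite element systems [11, 12]. Fix a finite-dimensional subcomplex $S^\bullet\subset\mathcal P\otimes E^\bullet$ containing $K$. For each simplex $F$ in $\mathbb R^n$, fix a subcomplex $N_F\subset S$, with $N_F=0$ when $\dim F=n$. Its elements are the fields with zero trace on $F$. Put
$$M_F=\bigcap_{G\subseteq F}N_G,\qquad A(F)=S/M_F,$$
where $G$ runs through the faces of $F$. The quotient maps $A(F)\to A(G)$ are called restrictions.

For a simplicial complex $\mathcal C$, let $A(\mathcal C)$ be the complex of families $(u_F)_{F\in\mathcal C}$, $u_F\in A(F)$, compatible with restriction. Let $V$ be the kernel of $A(\mathcal T)\to A(\Gamma)$. Thus $V$ consists of the piecewise-$S$ fields with $u_T-u_{T'}\in N_G$ for common faces $G$, and $u_T\in N_G$ for faces $G$ of $T$ in $\Gamma$.

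We impose four conditions.

- **(T1)** $A(F)\to A(\partial F)$ is onto.
- **(T2)** $0\to K\to A^0(F)\to A^1(F)\to\cdots$ is exact.
- **(T3)** The system is preserved by the rescalings $u\mapsto(h^wu_w(x_0+hx))_w$. For fixed $\dim F$, each $M_F^i$ has constant dimension and depends continuously on $F$.
- **(T4)** Let $U\subset\mathbb R^n$ be open and let $u$ be piecewise in $S$. Suppose that, whenever the relative interior of a simplex $G$ meets $U$, the pieces of $u$ adjacent to $G$ are congruent modulo $N_G$. The exterior piece $0$ is included if $G\subset\partial\Omega$. Then on $U$ the distribution $Du$ equals the piecewise derivative.

**Proposition 2.** If (T1)–(T4) hold and $V^i\subset\mathbb H^{a_i}(E^i)$ for all $i$, then $V^\bullet$ is a stable finite element discretization.

The proof occupies this section and the next. Property (P2) follows from (T4) with $U=O$.

**Norms and bounds.** Let $x_F$ be the barycenter of $F$, and $h_F$ the diameter of a cell containing it. Transport a fixed inner product on $S$ by the rescaling with parameters $(x_F,h_F)$. This induces inner products on $K$ and $A(F)$. By shape regularity, the resulting norms on $S$ for neighboring simplices are uniformly equivalent. "Bounded" will mean uniformly bounded in these norms.

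In this section we take all one-sided inverses and contractions to be Moore–Penrose inverses. By (T3) and induction, the maps being inverted depend continuously on the rescaled simplex and the ratios $h_G/h_F$. They have constant rank, since each is injective, is surjective, or is a differential in a complex with known dimensions and cohomology. The parameters range over a compact set, so the inverses are continuous and bounded.

**Degrees of freedom.** Let $B(F)=\ker(A(F)\to A(\partial F))$. The degrees of freedom on $F$ are the coordinates of the orthogonal projection $A(F)\to B(F)$. Adding simplices in order of dimension and using (T1), we see that they give an isomorphism
$$A(\mathcal C)\cong\bigoplus_{F\in\mathcal C}B(F).$$
This proves (P1).

Let $(C(\mathcal C;K),\delta)$ denote the simplicial cochain complex.

**Lemma 3.** There are cochain maps $I:A(\mathcal C)\to C(\mathcal C;K)$ and $W:C(\mathcal C;K)\to A(\mathcal C)$, and a map $P$ of degree $-1$ on $A(\mathcal C)$, such that
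$$IW=1,\qquad IP=0,\qquad 1-WI=DP+PD.\tag{2}$$
They commute with restriction to subcomplexes and are bounded on each simplex.

*Proof.* A *flag* $\phi=(G_0\subsetneq\dots\subsetneq G_q)$ is a $q$-simplex of the barycentric subdivision. We extend notation indexed by flags linearly to chains.

We first define $I_\phi:A^q(G_q)\to K$. For $q=0$, take a left inverse of $K\to A^0(G_0)$. For $q\ge1$, require
$$I_\phi D=I_{\partial\phi}.$$
This is solvable because $I_{\partial\phi}$ vanishes on $\ker D$. Indeed, by (T2) that kernel is $K$ if $q=1$. For $q\ge2$ it is the range of $D$, and $I_{\partial\phi}D=I_{\partial\partial\phi}=0$.

Set $(Iu)(F)=I_{\operatorname{sd}F}u$, where $\operatorname{sd}$ is the subdivision chain map. Then $I$ is a cochain map. On a single closed simplex it is a quasi-isomorphism, by (T2).

We construct $W$ and $P$ on $F$ by induction on $q=\dim F$. They are already defined on $\partial F$, so $I$ is a quasi-isomorphism there. By (T1) and the five lemma, $I$ is a quasi-isomorphism from $B(F)$ to $K$ placed in degree $q$. This map is therefore onto, and its kernel $B_0$ is exact. Consequently
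$$\pi:A(F)\to Z=\{(v,f)\in A(\partial F)\oplus C(F;K):Iv=f|_{\partial F}\},\qquad \pi u=(u|_{\partial F},Iu),$$
is onto with kernel $B_0$.

Let $s_0$ be a linear section of $\pi$, and let $D\eta+\eta D=1$ on $B_0$. The map $Ds_0-s_0D$ takes values in $B_0$ and anticommutes with $D$. Hence $s=s_0-\eta(Ds_0-s_0D)$ is a section commuting with $D$. Using the maps already defined on $\partial F$, put
$$Wf=s\big(W(f|_{\partial F}),f\big),\qquad Pu=\eta(u-s\pi u)+s\big(P(u|_{\partial F}),0\big).$$
These restrict correctly and satisfy $IW=1$ and $IP=0$. The two terms of $P$ contribute $1-s\pi$ and $s\pi-WI$ to $DP+PD$, which proves (2). ∎

The three maps preserve vanishing on $\Gamma$. This proves the first assertion of (P3).

## 4. Local commuting projections

We first build a smoothed version of $I$, following the idea of weight functions in [3, 14]. We then correct it to a projection by a local homotopy. Only stars of simplices are used, and these are always contractible.

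### Step 1. Test forms

Let $C_G$ be the complex of real cochains supported on simplices that contain $G$ and are not contained in $\Gamma'$. Take $x$ in the relative interior of $G$. Then $C_G$ is the kernel of a surjection between complexes computing $H^\bullet(\bar\Omega,\bar\Omega\setminus x)$ and $H^\bullet(\Gamma',\Gamma'\setminus x)$. The manifold hypotheses give two cases.

- If $G\subset\Gamma$, then $C_G$ is exact.
- Otherwise its only cohomology is $\mathbb R$ in degree $n$, detected by summing over positively oriented cells.

Also $C_{G'}\subset C_G$ when $G\subset G'$. We can therefore choose, by induction on $q$, cochains $c_\phi\in C_{G_0}^{n-q}$ such that:

- $c_{(G)}$ has sum $1$ if $G\not\subset\Gamma$;
- $c_\phi=0$ if $G_q\subset\Gamma$;
- $\delta c_\phi=(-1)^qc_{\partial\phi}$ for $q\ge1$.

They can be chosen bounded, because stars have finitely many combinatorial types.

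For each vertex $v$, choose $\psi_v\in C_c^\infty(\mathbb R^n)$ whose support misses every simplex not containing $v$. Arrange that $\sum_v\psi_v=1$ near $\bar\Omega$ and $|\nabla^m\psi_v|\le C_mh_v^{-m}$ on $\bar\Omega$. This is possible because $\Omega$ is Lipschitz, so the hat function $\lambda_v$ has Euclidean Lipschitz constant $O(h_v^{-1})$ on $\bar\Omega$. One takes cutoffs equal to $1$ on $\{\lambda_v\ge1/(n+1)\}$ and normalizes.

Whitney's map [25],
$$c\mapsto\sum_{v_0,\dots,v_j}c(v_0,\dots,v_j)\,\psi_{v_0}\,d\psi_{v_1}\wedge\dots\wedge d\psi_{v_j},$$
is a cochain map near $\bar\Omega$ and a right inverse of integration over simplices. Let $z_\phi$ be the image of $c_\phi$. It has compact support in $U_{G_0}$, where
$$U_G=\mathbb R^n\setminus\Big(\Gamma'\cup\bigcup_{F\in\mathcal T,\ F\not\supseteq G}F\Big).$$

For an integrable $E^q$-valued field $u$, define the distributional pairing
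$$\rho_\phi u=\int\Psi u\wedge z_\phi\in K .$$
If $Du$ is integrable on $U_{G_0}$, then Lemma 1(a) gives $\rho_\phi Du=\rho_{\partial\phi}u$.

The operator $\Psi$ commutes with rescaling, when rescaling acts on forms by pullback and also on $K$. Moving its derivatives onto $z_\phi$ therefore gives
$$\|\rho_\phi u\|\le C\sum_wh_{G_0}^{w-n}\|u_w\|_{L^1(\operatorname{st}G_0)},\tag{3}$$
where $\operatorname{st}G$ is the closed star of $G$.

### Step 2. A local homotopy

Let $V_G\subset A(\operatorname{st}G)$ consist of the elements vanishing on all simplices of $\Gamma$ that contain $G$. If $G\subset G'$, restriction maps $V_G$ to $V_{G'}$.

By Lemma 3, $V_G$ is homotopy equivalent to the cochains of a cone, relative to a subcone if $G\subset\Gamma$. It is thus exact in positive degrees. Its kernel in degree zero is $0$ if $G\subset\Gamma$, and $K$ otherwise. With $\kappa$ the cone contraction, the map $R_G=P+W\kappa I$ is bounded and satisfies $DR_GD=D$.

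By (T4), $\rho_\phi D=\rho_{\partial\phi}$ on $V_{G_0}$. We claim that there are bounded maps $g_\phi:V_{G_0}^{q+1}\to K$ with
$$I_\phi-\rho_\phi=g_\phi D+g_{\partial\phi}\quad\text{on }V^q_{G_0}.\tag{4}$$

Argue by induction on $q$, and put $e_\phi=I_\phi-\rho_\phi-g_{\partial\phi}$. If $q=0$, then $e_\phi$ vanishes on $\ker D$, by Lemma 1(a) and the normalization of $c_\phi$. If $q\ge1$, then $e_\phi D=g_{\partial\partial\phi}=0$, so again $e_\phi$ vanishes on $\ker D$. Thus $g_\phi=e_\phi R_{G_0}$ satisfies (4). The same induction shows that $g_\phi=0$ when $G_q\subset\Gamma$.

Set $(\rho u)(F)=\rho_{\operatorname{sd}F}u$ and $(gu)(F)=g_{\operatorname{sd}F}u$. Both cochains vanish on $\Gamma$. With $\tilde P=P+Wg$, equations (2) and (4) give
$$1=W\rho+D\tilde P+\tilde PD\quad\text{on }V.\tag{5}$$

### Step 3. The projection

On each cell $T$, let $Q_T$ be the weighted $L^2$-projection onto $S$. The weight is an affine image of a fixed nonnegative smooth bump function supported in the open cell. Thus $Q_T$ acts on distributions, and both $Q_Tu$ and $Q_TDu$ are bounded by the rescaled $L^1(T)$-norm of $u$.

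For each $F\not\subset\Gamma$, choose a cell $T(F)\supseteq F$. Let $Qu\in V$ have the same degrees of freedom on $F$ as $Q_{T(F)}u$. Then $Q$ is a projection onto $V$. Define
$$\Pi=W\rho+D\tilde PQ+\tilde PQD .$$
By (5), $\Pi$ is the identity on $V$. For $u\in\mathcal H^i$,
$$D\Pi u=W\rho Du+D\tilde PQDu=\Pi Du .$$

Each of $Q$, $\tilde P$ and $W\rho$ involves at most one layer of neighboring cells. Estimate (3) and the other local bounds control the rescaled $L^\infty(T)$-norm of $\Pi u$ by the rescaled $L^1(\omega_T)$-norm of $u$. Hölder's inequality gives (P4).

### Step 4. Continuous cohomology

Since $\Pi$ is a commuting projection, $H^i(V)\to H^i(\mathcal H)$ is injective.

Let $\Gamma=\emptyset$ or $\partial\Omega$, and take $X_w=H^{a_i-w}(\Omega)$ or $H^{a_i-w}_{\bar\Omega}(\mathbb R^n)$ respectively. Costabel and McIntosh [13] prove that the de Rham complexes on these Sobolev scales have cohomology $H^\bullet(\bar\Omega,\Gamma;\mathbb R)$, for all real exponents.

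In degree $i$, the complex $\bigoplus_w X_w\otimes E_w^\bullet$ has the same cocycles as $\mathcal H^\bullet$, and its coboundaries are coboundaries in $\mathcal H^\bullet$. Lemma 1(b) now gives
$$\dim H^i(\mathcal H)\le\dim K\cdot\dim H^i(\bar\Omega,\Gamma;\mathbb R)=\dim H^i(V).$$
This completes the proof of Proposition 2. ∎

## 5. Criteria for extension and conformity

The next lemma is the lattice decomposition of Hu, Lin and Wu [17]. Identify faces of a cell $T$ with nonempty subsets of $\{0,\dots,n\}$, and write $\beta(G)=\sum_{j\in G}\beta_j$.

**Lemma 4.** Let $b_1,\dots,b_n,m$ be integers with $b_{c+1}\ge2b_c$ and $m\ge2b_n+1$. Suppose that
$$S=\bigoplus_{\beta\in\mathbb N^{n+1},\,|\beta|=m}S_\beta,\qquad N_G=\bigoplus_{m-\beta(G)>b_{\operatorname{codim}G}}S_\beta\quad(G\subsetneq T).$$
Call $G$ *near* $\beta$ if $G=T$ or $m-\beta(G)\le b_{\operatorname{codim}G}$. Then each $\beta$ has a smallest near face $G(\beta)$, and (T1) holds on the faces of $T$.

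*Proof.* Let $G,G'$ be incomparable near faces, of codimensions $c\ge c'$. Then $0\le b_{c'}\le b_c\le b_n$, so
$$m-\beta(G\cap G')\le 2b_c<m.$$
Hence $G\cap G'$ is nonempty. Its codimension exceeds $c$, so it is near $\beta$. This proves the first claim.

It follows that $A(F)=\bigoplus_{G(\beta)\subseteq F}S_\beta$, and that restrictions are coordinate projections. In a compatible family on $\partial F$, every $\beta$-component equals the one on $G(\beta)$. Summing these components gives an extension. ∎

Next, for a piecewise polynomial $u$, call the difference between its distributional and piecewise derivatives $Du$ the *defect* of $u$.

**Lemma 5.** Condition (T4) follows from this property. Let $G\subset\{y=0\}$ have codimension $c\ge1$, in affine coordinates $(t,y)$. If all pieces of $u$ near a relative interior point of $G$ lie in $N_G$, then near that point the defect $f$ satisfies
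$$f(t,\varepsilon y)=o(\varepsilon^{-c})\quad\text{in distributions, as }\varepsilon\to0.\tag{6}$$

*Proof.* Suppose that $f\ne0$ on $U$. Choose $G$ of largest dimension whose relative interior meets $U\cap\operatorname{supp}f$. Then $c\ge1$, and near such a point $f$ is supported in $G$. So locally $f$ is a finite sum $\sum_\alpha f_\alpha(t)\,\partial^\alpha\delta_0(y)$.

Subtracting one polynomial piece from $u$ leaves $f$ unchanged and puts all adjacent pieces in $N_G$. Thus (6) holds. But
$$f(t,\varepsilon y)=\sum_\alpha\varepsilon^{-c-|\alpha|}f_\alpha(t)\,\partial^\alpha\delta_0(y),$$
so every $f_\alpha$ vanishes, a contradiction. ∎

We also use the standard fact that a piecewise polynomial lies in $H^s(O)$ if its derivatives of order less than $s$ do not jump across facets in $O$.

## 6. Proof of Theorem A

Take $S^i=\bigoplus_w\mathcal P_{k-w}\otimes E_w^i$. This is the part of weight at most $k$ of the polynomial complex. It resolves $K$ because $k\ge J$. Put
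$$\operatorname{ord}_Gu=\min_w\big(w+\text{order of vanishing of }u_w\text{ along }G\big).$$
For $G$ of codimension $c\ge2$, let $N_G=\{u\in S:\operatorname{ord}_Gu>r_c\}$.

For a facet $F$, let $\chi$ be the indicator of a half-space bounded by its hyperplane, and set
$$N_F^i=\{u\in S^i:\chi u\in\mathbb H_{\rm loc}^{a_i},\ D(\chi u)\in\mathbb H_{\rm loc}^{a_{i+1}}\},$$
with local Sobolev spaces on $\mathbb R^n$. For such $u$ we have $D(\chi u)=\chi Du$, since both sides are locally integrable. So $N_F$ is a subcomplex. Moreover,
$$\{\operatorname{ord}_F\ge a_{i+1}\}\subset N_F^i\subset\{\operatorname{ord}_F\ge a_i\}.\tag{7}$$

**Extension (T1).** Fix $i$, and temporarily replace $N_F^i$ on facets by the smaller space in (7). The barycentric monomials $\lambda^\beta e$, with $e\in E_w^i$ and $|\beta|=k-w$, satisfy
$$\operatorname{ord}_G(\lambda^\beta e)=k-\beta(G),$$
and they span each space defined by lower bounds on these orders. By (1), Lemma 4 applies to each weight $w$, with
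$$m=k-w,\qquad b_1=a_{i+1}-1-w,\qquad b_c=r_c-w\quad(c\ge2).$$
Thus the modified system satisfies (T1).

A compatible boundary family of the original system lifts to the modified one. One chooses representatives on the facets independently, because compatibility involves only faces of codimension at least two. So the original system satisfies (T1) too.

**Exactness (T2) in codimension at least two.** For cells, (T2) is the exactness of $S$. For other simplices it suffices to show that $M_F$ is exact.

Let $\dim F\le n-2$. Let $X_w$ consist of the polynomials of degree at most $k-w$ that vanish to order greater than $r_{\operatorname{codim}G}-w$ along every $G\subseteq F$. By Lemma 1(b), it is enough to prove that $X_{j+\bullet}\otimes\Lambda^\bullet$ is exact for $0\le j\le J$.

Take coordinates $(t,y)$ in which $F$ spans $\{y=0\}$, and let $Y=\sum_b y_b\,\partial_{y_b}$. Contraction with $Y$ lowers the form degree by one. It raises the polynomial degree by at most one, and raises the vanishing order along every $G\subseteq F$ by at least one. It therefore preserves the complex.

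The Lie derivative $d\iota_Y+\iota_Yd$ multiplies each monomial form by its degree in $(y,dy)$. A nonzero $p$-form in its kernel involves only $t$ and $dt$, so $p\le\dim F$. But then
$$r_{\operatorname{codim}F}-j-p\ge r_2-J-(n-2)\ge0 .$$
Its coefficients thus vanish on $F$, and so vanish identically, a contradiction. The Lie derivative is therefore invertible on this finite-dimensional complex. Since it is null-homotopic, the complex is exact.

**Exactness (T2) on facets.** Let $F=\{\lambda_0=0\}$ be a facet of a cell. Put $y=\lambda_0$ and $\sigma=\sigma(\nabla\lambda_0)$. Define $\theta_m(y)=y_+^m/m!$ for $m\ge0$, and $\theta_{m-1}=\theta_m'$ for all integers $m$.

For $u\in S$, both $\chi u$ and $D(\chi u)$ have unique finite expansions
$$\sum_a\sum_w f_{a,w}(t)\,\theta_{a-w}(y)$$
with polynomial coefficients. Call $f_a=(f_{a,w})_w$ the coefficient at level $a$. If $b$ is at least every weight, such a field lies in $\mathbb H^b_{\rm loc}$ exactly when $f_a=0$ for $a<b$. If a field has no terms below level $a$, the same holds for its image under $D$, whose coefficient at level $a$ is $\sigma f_a$.

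Filter $M_F$ by $\operatorname{ord}_F$. Let $\mathcal B_a$ be the span of the barycentric monomials $\lambda^\gamma$ on $F$ with
$$|\gamma|=k-a,\qquad k-\gamma(G)>r_{\operatorname{codim}G}\quad\text{for all }G\subsetneq F .$$
This space does not depend on $i$ or $w$. We claim that the coefficient at level $a$ identifies the graded piece of $M_F^i$ at that level with $\mathcal B_a\otimes Z_a^i$, where
$$Z_a^i=\begin{cases}E^i,&a\ge a_{i+1},\\ \ker\sigma^i,&a_i\le a<a_{i+1},\\0,&a<a_i.\end{cases}$$

The monomial description of the $N_G$ shows that the coefficient lies in $\mathcal B_a\otimes E^i$. The last case follows from (7). In the first case, $\lambda^\gamma\otimes e$ is attained by
$$\big(\lambda^\gamma\lambda_0^{a-w}e_w/(a-w)!\big)_w\in M_F^i .$$
In the middle case, the condition on $D(\chi u)$ forces $\sigma f_a=0$. Conversely, if $\sigma e=0$, then $e=\sigma e'$ by Lemma 1(c). The first case, in degree $i-1$, gives a field with coefficient $\lambda^\gamma\otimes e'$. Its image under $D$ has coefficient $\lambda^\gamma\otimes e$. This proves the claim.

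Each $Z_a^\bullet$ is zero or has the form
$$0\to E^0\to\dots\to E^{i-1}\to\ker\sigma^i\to0,$$
which is exact by Lemma 1(c). Hence $M_F$ is exact.

**Continuity (T3).** Invariance under rescaling is immediate. The space $M_F^i$ is defined by linear equations that depend continuously on $F$. Its dimension is constant by the monomial description and, on facets, by the graded pieces above. Here we use that the ranks in an exact symbol sequence do not depend on $\xi$.

**Conformity (T4).** On facets, the defect vanishes by the definition of $N_F$. In codimension $c\ge2$, pieces in $N_G$ satisfy $u_w(t,\varepsilon y)=O(\varepsilon^{r_c+1-w})$. Each derivative costs at most one power of $\varepsilon$, so
$$f_{w'}(t,\varepsilon y)=O(\varepsilon^{r_c+1-w'}).$$
Condition (1) with $i=L$ gives $w'\le a_L\le r_2+2\le r_c+c$. Thus (6) holds.

Finally, (7) gives $V^i\subset\mathbb H^{a_i}(E^i)$, so Proposition 2 applies. Conversely, the jump of any piecewise-$S^i$ field in $\mathcal H^i$ across a facet $F\not\subset\Gamma'$ lies in $N_F^i$. Indeed, the relevant polynomial coefficients vanish on $F$, and hence identically. So $V^i$ is exactly the space in Theorem A. ∎

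## 7. Proof of Theorem B

Take $S^i=\mathcal P_k^-(E^i)$. For $G\subset\{y=0\}$ of codimension $c\ge1$, let $N_G$ consist of the fields in $S$ all of whose terms have degree greater than $r_c$ in $(y,dy)$.

Equivalently, these fields lie in the $(r_c+1)$st power of the ideal generated by the $y_b$ and $dy_b$ in the algebra of polynomial tensor fields. So $N_G$ does not depend on the coordinates. The operator $D$ preserves multidegrees, because it commutes with diagonal linear maps. Hence $S$ and $N_G$ are subcomplexes. Affine invariance gives (T3).

**Conformity (T4).** If all pieces of $u$ lie in $N_G$, its pullback under $(t,y)\mapsto(t,\varepsilon y)$ is $O(\varepsilon^{r_c+1})$. Since $D$ commutes with pullback, the same holds for the defect $f$. A nonzero tensor component has at most $c\ell$ factors $dy$, so
$$f(t,\varepsilon y)=O(\varepsilon^{r_c+1-c\ell}).$$
Since $r_c\ge2^{c-1}(\ell-1)\ge c(\ell-1)$, condition (6) holds.

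The components of a jump across a facet vanish to order at least $r_1+1-\ell\ge a_i-m_i$. Thus $V^i\subset\mathbb H^{a_i}(E^i)$.

**The shape functions resolve $K$.** Suppose that $p\in K$ is homogeneous of degree at least $\ell$ in $(x_1,dx_1)$. Let $\chi$ be the indicator of $\{x_1>0\}$. The scaling argument just given shows that $D(\chi p)=0$. By Lemma 1(c), $\chi p$ is a polynomial, so $p=0$. Therefore
$$\text{every multidegree occurring in }K\text{ has all entries at most }\ell-1.\tag{8}$$
In particular, $K\subset S^0$.

Fix an origin. Polynomial tensor fields form a direct sum of irreducible polynomial representations of $GL_n$. In the representation with highest weight $\nu_1\ge\dots\ge\nu_n$, the largest entry of any weight is $\nu_1$. Translations can only lower multidegrees. Hence $S^i$ is the sum of the isotypic components with $\nu_1\le k$. Since $D$ is equivariant, $S$ is a direct summand of the polynomial complex, and it resolves $K$.

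**Extension (T1).** We need a barycentric grading of $\mathcal P_k^-(E)$. Representation theory was used for a related purpose, for double forms with tangential continuity, in [6].

Let $E$ have rank $m$. Using the barycentric coordinates of a cell, identify $\mathbb R^n$ with the hyperplane $x_0:=\sum_j\lambda_j=1$ in $\mathbb R^{n+1}$. Put
$$\hat u=x_0^{k+m}\pi_0^*u,\qquad \pi_0(z)=z/x_0 .$$
The coefficients of $\hat u$ are homogeneous of degree $k$, with only powers of $x_0$ in their denominators. Also $\hat u$ is *horizontal*: it vanishes when the Euler field is inserted in any slot. A horizontal field with this homogeneity is determined by its pullback to any hyperplane that misses the origin.

Affine coordinates on $\mathbb R^n$ extend to linear coordinates $x_0,x_1,\dots,x_n$. The fields $u$ and $\hat u$ have the same multidegrees in $x_1,\dots,x_n$.

**Lemma 6.** A polynomial field $u$ lies in $\mathcal P_k^-(E)$ if and only if $\hat u$ is polynomial.

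*Proof.* Suppose that $\hat u$ is polynomial. Each of its multihomogeneous parts is horizontal. A nonzero horizontal field has a nonzero component with no factor $dx_1$, because the Euler field and the $\partial_j$, $j\ne1$, span the tangent space where $x_1\ne0$. That component has degree at most $k$ in $(x_1,dx_1)$. This applies to every affine coordinate, so $u\in\mathcal P_k^-(E)$.

For the converse, the fields with polynomial $\hat u$ form a $GL_n$-invariant subspace. It suffices to treat a highest weight vector $u$ of weight $\nu$, with $\nu_1\le k$. Then $\hat u$ is invariant under $x_j\mapsto x_j+sx_1$ for $j\ge2$. Its pullback $v$ to $\{x_1=1\}$ therefore has coefficients depending only on $x_0$.

Each term of $v$ thus has $\nu_2+\dots+\nu_n$ factors among $dx_2,\dots,dx_n$, and hence $m-|\nu|+\nu_1$ factors $dx_0$. Its degree in $(x_0,dx_0)$ is $k+m-|\nu|$. Its coefficient is therefore a multiple of $x_0^{k-\nu_1}$, so $v$ is polynomial.

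With $\pi_1(z)=z/x_1$, we have $\hat u=x_1^{k+m}\pi_1^*v$. The denominators of $\hat u$ are then both powers of $x_1$ and powers of $x_0$. So $\hat u$ is polynomial. ∎

Pullback by $GL_{n+1}$ preserves polynomiality, homogeneity and horizontality. On $u$ it acts by a projective pullback times a scalar function, so it also preserves the condition of taking values in $E$. Decomposing under diagonal maps in the coordinates $\lambda$ gives
$$\mathcal P_k^-(E)=\bigoplus_{|\beta|=k+m}S_\beta,$$
where $\beta\in\mathbb N^{n+1}$ is the multidegree of $\hat u$ in $(\lambda,d\lambda)$.

For a face $G$, take $y=(\lambda_j)_{j\notin G}$. In coordinates $(x_0,t,y)$, homogenization preserves the degree in $(y,dy)$. The description of $N_G$ by ideals then shows that
$$N_G=\bigoplus_{|\beta|-\beta(G)>r_{\operatorname{codim}G}}S_\beta .$$
Lemma 4 proves (T1).

**Exactness (T2).** The case of a cell is proved above. Let $\dim F<n$. For a flag $\phi=(G_0,\dots,G_q)$ of faces of $F$, put
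$$S_\phi=S/(N_{G_0}+\dots+N_{G_q}).$$

Choose affine coordinates in which every $G_j$ spans a coordinate subspace. The denominator is a sum of multidegree components of $S$. By (8) and $r_c\ge c(\ell-1)$, none of these multidegrees occurs in $K$. Hence $S_\phi$ resolves $K$.

Now consider the sequence, with simplicial coboundary maps,
$$0\to A(F)\to\bigoplus_{\dim\phi=0}S_\phi\to\bigoplus_{\dim\phi=1}S_\phi\to\cdots.\tag{9}$$
In degree $\beta$ it is zero if $G(\beta)\not\subseteq F$. Otherwise it is the augmented cochain complex, with coefficients in $S_\beta$, of the flags of faces of $F$ near $\beta$. These flags form a cone with apex $G(\beta)$. So (9) is exact.

The double complex $\bigoplus_\phi S_\phi^\bullet$ therefore has the cohomology of $A(F)$. Taking $D$-cohomology first gives instead the $K$-valued cochains of the barycentric subdivision of $F$, whose cohomology is $K$ in degree zero. This proves (T2), and Proposition 2 finishes the proof. ∎

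**Example.** For the Hessian complex with $n=3$, $r=(1,2,4)$ and $k=9$, the numbers of degrees of freedom per simplex are as follows.

| | $V^0$ | $V^1$ | $V^2$ | $V^3$ |
|---|---|---|---|---|
| Vertex | 35 | 60 | 32 | 3 |
| Edge | 8 | 54 | 48 | 6 |
| Face | 7 | 93 | 146 | 56 |
| Cell | 4 | 120 | 280 | 168 |

Each alternating row sum is $(-1)^{\dim F}\dim K=\pm4$, as the proof of Lemma 3 requires.

## 8. Proof of Theorem C

For part 1, the transpose of $D^0$ is a map of graded free $\mathbb R[\partial]$-modules. By Hilbert's syzygy theorem it extends to a finite graded free resolution of its cokernel. The graded dual is a complex of finite type.

For part 2, there are $\zeta\in\mathbb C^n\setminus0$ and a complex vector $e\ne0$ with $\sigma(\zeta)e=0$. This is classical [24]. If there were none, the Nullstellensatz would put all monomials of some degree in the ideal of maximal minors of the symbol. By Cramer's rule, all solutions would then be polynomials of bounded degree.

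Thus $f(\zeta\cdot x)e$ solves $D^0u=0$ for every complex polynomial $f$. On a sufficiently fine mesh there are cells $T,T'$ such that $x\mapsto\zeta\cdot x$ sends $\omega_T$ and $\omega_{T'}$ into disjoint closed discs. By Runge's theorem there are polynomials $f_j$ converging uniformly to $1$ near the first disc and to $0$ near the second. Their derivatives converge as well.

Suppose that $\Pi$ exists, and extend it complex-linearly. Put $v_j=\Pi(f_j(\zeta\cdot x)e)$. The local bound gives $v_j\to e$ in $L^2(T)$ and $v_j\to0$ in $L^2(T')$.

But $D^0v_j=0$, so $v_j$ is smooth by elliptic regularity. A smooth piecewise polynomial on a connected domain is a single polynomial. On polynomials of bounded degree, the $L^2(T)$- and $L^2(T')$-norms are equivalent. This is a contradiction. ∎
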